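\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\diag}{\operatorname{diag}}

\title{Counterexamples to a Conjecture of Einsiedler, Lindenstrauss, Michel and Venkatesh on Large Compact Orbits}
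\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We disprove the conjecture that compact diagonal orbits whose volume is at least a fixed power of their discriminant have only algebraic limit measures. On the compact quotient of $\operatorname{PGL}_d(\R)$ attached to any division algebra of composite degree $d$, we construct such orbits whose limits are non-algebraic probability measures. On the space of lattices, we construct such orbits with escape of mass for every $d\geq2$ and every exponent below $\frac12-\frac1{2d}$. We also confirm a prediction of the same authors about scarring on compact quotients.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:Intro}
Let $d\geq 2$, let $G=\operatorname{PGL}_d(\R)$, let $A<G$ be the full diagonal group, and let $\Gamma<G$ be an arithmetic lattice. The basic example is $X_d=\operatorname{PGL}_d(\Z)\backslash G$, the space of lattices in $\R^d$ up to homothety. A compact orbit $xA\subseteq\Gamma\backslash G$ carries a unique $A$-invariant probability measure $\mu_{xA}$. Its size can be measured geometrically by its volume $\vol(xA)$, or arithmetically by its discriminant $\disc(xA)$. For the lattices considered below, these satisfy
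$$\log\disc(xA)\ll\vol(xA)\ll_{\varepsilon}\disc(xA)^{\frac12+\varepsilon}$$
(see \cite[\S1.2]{ELMV}). A probability measure on $\Gamma\backslash G$ is called \emph{algebraic} if it is invariant under a closed subgroup of $G$ and is supported on one closed orbit of this subgroup.

Einsiedler, Lindenstrauss, Michel and Venkatesh showed in \cite{ELMV} that compact $A$-orbits need not equidistribute. In their examples, the volume is only a power of $\log\disc(xA)$, and they conjectured that small volume is the only obstruction.

\begin{conjecture}[Conjecture 1.11 in \cite{ELMV}]
\label{conj}
Let $\rho>0$, and let $x_kA$ be compact orbits with $\vol(x_kA)\geq\disc(x_kA)^{\rho}$. Then every weak$^*$ limit of the measures $\mu_{x_kA}$ is algebraic.
\end{conjecture}

The conjecture is stated in \cite{ELMV} for all $\R$-split groups, and the case $d=2$ is explicitly included. As explained in \cite[\S1.6]{ELMV}, on $X_2$ it holds for $\rho$ close to $\frac12$ by subconvexity, and for every $\rho>\frac14$ under the generalized Riemann hypothesis. On compact quotients coming from division algebras of prime degree $d\geq3$, every limit dominates a positive multiple of the Haar measure \cite[Corollary 1.7]{ELMV}. On $X_3$, whole packets of compact orbits equidistribute \cite{ELMV3}.

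Without a condition on the volume, much wilder limits occur. The constructions go back to the polynomials $\prod_i(T-a_i)-1$, which Cassels \cite{C} used to study Minkowski's conjecture (see also \cite{ABC}). The point is that if $\theta$ is a root, then all the numbers $\theta-a_i$ are units.

\begin{theorem}[Shapira \cite{S}]
\label{Shapira}
There are compact orbits $x_kA\subseteq X_d$ with $\mu_{x_kA}\rightarrow0$.
\end{theorem}

\begin{theorem}[Solan and Yifrach \cite{SY}]
\label{SY}
Every number in $(0,1]$ is the total mass of a limit of measures $\mu_{x_kA}$ on $X_d$. Moreover, any countable family of $A$-ergodic probability measures on $X_d$ appears with positive weights in one such limit.
\end{theorem}

Soffer Aranov \cite{SA} proved Theorem \ref{Shapira} in positive characteristic. In that paper, the $a_i$ are taken to have a common factor, so that the units preserve a prescribed translate of the lattice, and this yields counterexamples to the uniqueness part of Minkowski's conjecture. In this paper, we shall use common factors of the $a_i$ to control the units at two primes in opposite ways. At one prime the units will be very close to $1$, which lets us move the orbit to a prescribed position. At the other prime they will generate a large group, which makes the volume large. This leads to counterexamples to Conjecture \ref{conj}, including ones where the space is compact.

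\subsection{The Division Algebra Setting}
\label{subsec:Setting}
Throughout, $n=d-1$. Let $B$ be a central simple algebra of degree $d$ over $\Q$ with a fixed isomorphism $B\otimes\R\cong M_d(\R)$, and let $\cO\subseteq B$ be a maximal order. Let $\Gamma$ be the image of $\cO^{\times}$ in $G$, and put $X_B=\Gamma\backslash G$. If $B=M_d(\Q)$ and $\cO=M_d(\Z)$, then $X_B=X_d$. If $B$ is a division algebra, then $X_B$ is compact. These are the two main settings of \cite{ELMV}. For a subring $\mathcal{R}\subseteq B$, we write $\mathcal{R}^1$ for its group of elements of reduced norm $1$.

An orbit $\Gamma gA$ is compact exactly when
$$K=\{\alpha\in B:g^{-1}\alpha g\text{ is diagonal}\}$$
is a totally real field of degree $d$. We call $K$ the field of the orbit and $K\cap\cO$ its order. The volume and the discriminant of the orbit are the regulator and the discriminant of its order. This agrees with \cite[\S4]{ELMV} up to constant factors, which play no role here. In particular, if $I$ is an order in a totally real field with real embeddings $\sigma=(\sigma_1,\dots,\sigma_d)$, then the lattice $\sigma(I)\in X_d$ has a compact orbit whose order is $I$.

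\begin{definition}
\label{def:subfield}
Suppose that $B$ is a division algebra and that $d=rm$ with $r,m\geq2$. Let $L<G$ be the group of block diagonal matrices with $m$ blocks of size $r$. We call $Y=\Gamma gL$ a \emph{subfield orbit} if there is a field $F\subseteq B$ such that $g^{-1}(F\otimes\R)g$ is the algebra of matrices which are scalar on each block.
\end{definition}

The centralizer of $F$ in $B$ is a division algebra, and $gLg^{-1}$ is the group of its invertible real points modulo scalars. Hence subfield orbits are compact. They are $A$-invariant, and the field of any compact $A$-orbit in $Y$ contains a copy of $F$.

\subsection{Main Results}
\label{subsec:Main}
Our first result says that a single large orbit can divide its time between any number of subfield orbits.

\begin{theorem}
\label{main}
Let $B$ be a division algebra of composite degree $d$, and let $Y_1,\dots,Y_s\subseteq X_B$ be subfield orbits of $L$. Then there are $\rho>0$ and compact orbits $x_kA\subseteq X_B$ such that
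\begin{enumerate}
\item $\vol(x_kA)\rightarrow\infty$ and $\vol(x_kA)\geq\disc(x_kA)^{\rho}$,
\item the field of $x_kA$ has Galois group $S_d$, and
\item every weak$^*$ limit $\mu$ of $\mu_{x_kA}$ satisfies $\mu(Y_i)>0$ for $i=1,\dots,s$.
\end{enumerate}
\end{theorem}

By the second property, none of the orbits $x_kA$ is contained in a subfield orbit.

\begin{corollary}
\label{false}
Conjecture \ref{conj} is false on $X_B$ for every division algebra $B$ of composite degree.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{false}]
By weak approximation, there are totally real fields $F\subseteq K$ of degrees $m$ and $d$ such that $K$ is totally ramified at every prime where $B$ ramifies. Then $K$ embeds in $B$, and diagonalizing it gives a subfield orbit $\Gamma gL$. The orbits $\Gamma\beta gL$ with $\beta\in B^{\times}$ are subfield orbits as well. Each is nowhere dense, while their union is dense. Hence there are infinitely many subfield orbits.

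Let $\mu$ be an $A$-invariant algebraic measure, and let $H\supseteq A$ be its stabilizer, so that $\operatorname{supp}\mu$ is one $H$-orbit. The Lie algebra of $H$ is the sum of that of $A$ and some root spaces. There are finitely many such algebras, and each is self-normalizing, so that its normalizer in $G$ is a real algebraic group with identity component $H^{\circ}$. Thus $[H:H^{\circ}]\leq s_0$, where $s_0$ depends only on $d$.

Suppose that an orbit $xH^{\circ}$ meets $xL$ in a set of positive measure. The set $\{h\in H^{\circ}:xh\in xL\}$ is a countable union of cosets of $H^{\circ}\cap L$, so $H^{\circ}\subseteq L$ and $xH^{\circ}\subseteq xL$. Therefore $\mu$ gives positive mass to at most $s_0$ distinct $L$-orbits. Now apply Theorem \ref{main} to $s_0+1$ distinct subfield orbits.
\end{proof}

On the space of lattices, the conjecture fails in every dimension, and in a wide range of exponents.

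\begin{theorem}
\label{escape}
Let $d\geq2$ and $0<\rho<\frac12-\frac1{2d}$. Then there are compact orbits $x_kA\subseteq X_d$ with $\disc(x_kA)\rightarrow\infty$ and $\vol(x_kA)\geq\disc(x_kA)^{\rho}$, such that every weak$^*$ limit $\mu$ of $\mu_{x_kA}$ satisfies
$$\mu(X_d)<1\qquad\text{and}\qquad\mu(X_d)\ll_d\rho^{d-1}.$$
\end{theorem}

For $d=2$ the range is $\rho<\frac14$. Thus the exponent $\frac14$ which comes from the generalized Riemann hypothesis cannot be lowered. As $d$ grows, the range approaches the exponent $\frac12$ of a whole packet.

Our last result concerns collections of orbits. For a finite collection $\mathcal{Y}$ of compact orbits, let $\vol(\mathcal{Y})$ be their total volume, and let $\mu_{\mathcal{Y}}$ be the average of their measures, weighted by volume. In \cite[\S1.5]{ELMV}, the following statement is predicted and left open.

\begin{theorem}
\label{scar}
Let $B$ be a division algebra of degree $d\geq3$, and let $x_0A\subseteq X_B$ be a compact orbit. Then there are $\alpha>0$, numbers $\Delta_k\rightarrow\infty$, and collections $\mathcal{Y}_k$ of compact orbits with discriminants in $[\Delta_k,2\Delta_k]$, such that $\vol(\mathcal{Y}_k)\gg\Delta_k^{\alpha}$ and every weak$^*$ limit of $\mu_{\mathcal{Y}_k}$ gives positive mass to $x_0A$.
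\end{theorem}

\begin{remark}
\label{credit}
The closest earlier work is \cite{SY}. The idea of moving an orbit of Cassels' type to a prescribed position by a Hecke correspondence, after arranging that its units act trivially on the Hecke neighbours, is due to Solan and Yifrach, and Theorem \ref{scar} carries it over to compact quotients. Their examples of partial escape of mass also come from Hecke neighbours, and it may be possible to extract from them the escape of mass in Theorem \ref{escape} for some $\rho>0$. The point of that theorem is its range. The suborders which we use for it appear, for another purpose, in \cite{DGL}. The new step in Theorem \ref{main} is to position the orbit at a real and a $p$-adic place simultaneously, and then to enlarge it in a $p$-adic direction which lies inside $L$.
\end{remark}

\begin{remark}
Our orders are far from maximal, and the exponent in Theorem \ref{main} is small. We do not decide Conjecture \ref{conj} for maximal orders, or for division algebras of prime degree. We also do not know whether the range in Theorem \ref{escape} is optimal for $d\geq3$.
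\end{remark}

\subsection{Structure of this Article}
In \S\ref{sec:Simplex}, we recall a covering property of the standard simplex. In \S\ref{sec:Construction}, we construct the fields which are used in all the proofs, and we deduce Theorem \ref{escape}. In \S\ref{sec:Compact}, we derive Theorems \ref{main} and \ref{scar} from a proposition which places these fields in a prescribed position inside $B$. That proposition is proved in \S\ref{sec:Position}.

\section{Escape of Mass}
\label{sec:Mass}
Let $\R_0^d=\{\mathbf{y}\in\R^d:\sum_iy_i=0\}$, let $\mathbf{e}_i$ be the standard basis of $\R^d$, and let $\mathbf{1}=(1,\dots,1)$. Every element of $A$ has the form $\exp(\mathbf{y})\epsilon$, where $\mathbf{y}\in\R_0^d$ and $\epsilon$ is a diagonal matrix of signs.

The measure $\mu_{xA}$ is the limit of averages over large balls in $A$. Hence, if $E\subseteq\R_0^d$ is a periodic set and $x\exp(\mathbf{y})\epsilon\in Z$ for all $\mathbf{y}\in E$ and all $\epsilon$, then $\mu_{xA}(Z)$ is at least the density of $E$. All our bounds on measures are obtained in this way.

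\subsection{Simplex Sets}
\label{sec:Simplex}
The vectors $\mathbf{1}-d\mathbf{e}_i$ form the standard simplex set. They span a lattice $\Lambda_*\subseteq\R_0^d$, which is the orthogonal projection of $d\Z^d$. For a lattice $\Lambda\subseteq\R_0^d$, define
$$f_{\Lambda}(\mathbf{y})=\min_{\boldsymbol{\lambda}\in\Lambda}\max_i\,(y_i+\lambda_i).$$
The next lemma is a form of the covering property in \cite[Proposition 3.8]{S}. We give the short proof.

\begin{lemma}
\label{covering}
For $0<\tau<1$, the set $E_{\tau}=\{\mathbf{y}\in\R_0^d:f_{\Lambda_*}(\mathbf{y})\geq(1-\tau)\frac n2\}$ has density less than $1$, and its density is $\ll_d\tau^n$.
\end{lemma}

\begin{proof}
The first claim holds since $f_{\Lambda_*}$ is continuous and vanishes at $0$. For the second, view the coordinates of $\mathbf{y}$ as points $z_1,\dots,z_d$ of the circle $\R/d\Z$, listed in cyclic order. Let $g_j$ be the gap from $z_j$ to $z_{j+1}$. Lift the points to an interval of length $d$ which ends at $z_j$, and project to $\R_0^d$. This gives an element of $\mathbf{y}+\Lambda_*$ whose largest coordinate is
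$$m_j=\frac1d\sum_{i\neq j}(\text{length of the arc from $z_i$ to $z_j$}).$$
The two arcs between a pair of points have total length $d$, so the mean of the $m_j$ is $\frac n2$. Moreover, $m_{j+1}-m_j=g_j-1$.

If $\mathbf{y}\in E_{\tau}$, then every $m_j$ is at least $(1-\tau)\frac n2$. Hence $m_j=\frac n2+O(\tau)$ and $g_j=1+O(\tau)$ for all $j$. Thus $\mathbf{y}$ is within $O(\tau)$ of one of $n!$ points of $\R_0^d/\Lambda_*$.
\end{proof}

\subsection{Construction of the Orbits}
\label{sec:Construction}
\subsubsection{The Polynomials}
Fix a squarefree integer $c>1$ which is divisible by every prime where $B$ ramifies. Fix distinct integers $b_1,\dots,b_d$ such that $Q(T)=\prod_i(T-b_i)$ has $n$ distinct critical values. This is possible, since the condition defines a non-empty Zariski open set. For a positive multiple $t$ of $c$, define
$$P_t(T)=\prod_{i=1}^d(T-tb_i)-c.$$
Let $\theta$ be a root of $P_t$, and put $K_t=\Q(\theta)$ and $\omega_i=\theta-tb_i$, so that $\prod_i\omega_i=c$. Cassels' polynomials have $1$ in place of $c$. We use $c$ in order to embed $K_t$ in $B$. From now on, implied constants may depend on $B$ and on all fixed choices.

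\begin{lemma}
\label{poly}
For every large multiple $t$ of $c$, the field $K_t$ is totally real of degree $d$, and it embeds in $B$ with $\theta\in\cO$. Its real embeddings can be ordered so that
\begin{equation}
\label{eqn:sizes}
|\sigma_i(\omega_i)|\asymp t^{-n}\qquad\text{and}\qquad|\sigma_j(\omega_i)|\asymp t\quad\text{for }j\neq i.
\end{equation}
Moreover, $\disc\Z[\theta]\asymp t^{dn}$, and the Galois group of $P_t$ is $S_d$ for all but $O(N^{1/2}\log N)$ values $t\leq N$.
\end{lemma}

\begin{proof}
The polynomial $P_t$ is Eisenstein at every prime dividing $c$. So it is irreducible, and $K_t\otimes\Q_v$ is a field whenever $B$ ramifies at $v$. By the local-global principle for splitting fields, $K_t$ embeds in $B$. The ring $\Z[\theta]$ lies in some maximal order. Since $B$ splits over $\R$, Eichler's theorem shows that all maximal orders of $B$ are conjugate (see \cite[\S\S32--35]{R} for these facts). Hence we may assume that $\theta\in\cO$.

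For large $t$, the values $P_t(tb_i-1)$ and $P_t(tb_i+1)$ have opposite signs. So there is a real root $\sigma_i(\theta)$ within distance $1$ of $tb_i$. This gives the second estimate in (\ref{eqn:sizes}) and the size of the discriminant. The first estimate then follows from $\prod_i\omega_i=c$.

Finally, $P_t(tT)=t^d(Q(T)-ct^{-d})$. The Galois group of $Q(T)-z$ over $\C(z)$ is $S_d$, and the inertia groups at the critical values of $Q$ are generated by transpositions \cite[\S4.4]{Se}. These values are non-zero, so the cyclic cover $z=ct^{-d}$ is unramified over them. Hence the Galois group over $\C(t)$ is a normal subgroup of $S_d$ which contains a transposition, so it equals $S_d$. The last claim follows from the quantitative form of Hilbert's irreducibility theorem \cite[\S3.4]{Se}.
\end{proof}

\subsubsection{The Units}
For $\alpha\in K_t^{\times}$, let $\Log\alpha$ be the orthogonal projection of $(\log|\sigma_j(\alpha)|)_j$ to $\R_0^d$. By (\ref{eqn:sizes}),
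\begin{equation}
\label{eqn:simplex}
\Log\omega_i=(\mathbf{1}-d\mathbf{e}_i)\log t+O(1)\qquad\text{and}\qquad\sum_{i=1}^d\Log\omega_i=0.
\end{equation}
Let $U_t$ be the group generated by $u_i=\omega_i/\omega_d$ for $i=1,\dots,n$.

\begin{lemma}
\label{units}
The group $U_t$ consists of units of norm $1$, and $U_t\subseteq1+\frac tc\Z[\theta]$. For large $t$, the group $\Log U_t$ is a lattice in $\R_0^d$ with a basis $d(\mathbf{e}_d-\mathbf{e}_i)\log t+O(1)$, $i=1,\dots,n$.
\end{lemma}

\begin{proof}
All the $\omega_i$ have the same norm, since $P_t(tb_i)=-c$. For all $i$ and $j$,
$$\frac{\omega_i}{\omega_j}=1+\frac{t(b_j-b_i)}{\omega_j}=1+\frac tc(b_j-b_i)\prod_{l\neq j}\omega_l.$$
This proves the first claim, and the second follows from (\ref{eqn:simplex}).
\end{proof}

Thus the units are close to $1$ at every prime which divides $t$ to a high power. We next look at a prime which divides $t$ only once.

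\begin{definition}
A prime $p>d$ is \emph{good} if it does not divide $c\prod_{i<j}(b_i-b_j)$ and $T^d-c$ splits into linear factors modulo $p$. Given a good prime $p$, a multiple $t$ of $cp$ is \emph{admissible} if $p^2\nmid t$ and $t$ is large enough for Lemmas \ref{poly} and \ref{units}.
\end{definition}

Every sufficiently large prime which splits completely in the splitting field of $T^d-c$ is good. If $t$ is admissible, then $P_t\equiv T^d-c\pmod p$. By Hensel's lemma, $P_t$ has roots $\vartheta_1,\dots,\vartheta_d\in\Z_p^{\times}$ which are distinct modulo $p$. Let $\varsigma_j:K_t\rightarrow\Q_p$ be the embedding with $\varsigma_j(\theta)=\vartheta_j$.

\begin{lemma}
\label{padic}
Let $t$ be admissible and let $k\geq1$.
\begin{enumerate}
\item\label{one} The subgroup $\{u\in U_t:\varsigma_1(u)\equiv\varsigma_2(u)\bmod p^k\}$ has index at least $p^{k-1}$ in $U_t$.
\item\label{all} The subgroup $U_t\cap(\Z+p^k\Z[\theta])$ has index at least $p^{kn-dn/2}$ in $U_t$.
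\end{enumerate}
\end{lemma}

\begin{proof}
We have $\varsigma_j(u_1)\equiv1+t(b_d-b_1)\vartheta_j^{-1}\pmod{p^2}$. Hence $\varsigma_1(u_1)/\varsigma_2(u_1)$ is congruent to $1$ modulo $p$ but not modulo $p^2$. Since $p$ is odd, its order modulo $p^k$ is $p^{k-1}$. This proves (\ref{one}).

For (\ref{all}), consider the $p$-adic logarithms
$$\log\varsigma_j(u_i)=-\sum_{l\geq1}\frac{t^l}{l}\,(b_i^l-b_d^l)\,\vartheta_j^{-l},\qquad1\leq i,j\leq n.$$
Since $p>d$, the valuation of $t^l/l$ equals $l$ for $l\leq n$, and it is at least $n+1$ for $l>n$. Expand the determinant of this $n\times n$ matrix by the Cauchy--Binet formula. The term with $l$ ranging over $\{1,\dots,n\}$ is
$$\pm\frac{t^{dn/2}}{n!}\det(b_i^l-b_d^l)_{i,l\leq n}\det(\vartheta_j^{-l})_{l,j\leq n}.$$
By Vandermonde's formula both determinants are $p$-adic units, so this term has valuation $dn/2$. Every other term has larger valuation. Therefore the image of the homomorphism
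$$U_t\rightarrow(\Z/p^k\Z)^n,\qquad u\mapsto(\log\varsigma_j(u))_{j\leq n},$$
has at least $p^{kn-dn/2}$ elements.

If $u\in U_t\cap(\Z+p^k\Z[\theta])$, then the $d$ numbers $\log\varsigma_j(u)$ are congruent modulo $p^k$. Their sum is $0$ and $p\nmid d$, so they all vanish modulo $p^k$. Thus $u$ lies in the kernel, which proves (\ref{all}).
\end{proof}

We convert these indices into volumes as follows. The regulator of a totally real field of degree $d$ is bounded below in terms of $d$. Hence every order $I\subseteq K_t$ has regulator
\begin{equation}
\label{eqn:regulator}
\operatorname{Reg}(I)=[\cO_{K_t}^{\times}:I^{\times}]\operatorname{Reg}(\cO_{K_t})\gg[U_t:U_t\cap I].
\end{equation}

\subsubsection{The Lattices}
We can now prove Theorem \ref{escape}. The lattice will come from the order $\Z+p^k\Z[\theta]$. Passing to this order multiplies the volume by about $p^{kn}$, but it lengthens the short vectors coming from $\Z[\theta]$, after normalization, by a factor of only $p^{k/d}$.

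\begin{proof}[Proof of Theorem \ref{escape}]
Take $B=M_d(\Q)$ and $c=2$, and fix a good prime $p$. Put $\tau_0=\frac{2\rho}{n(1-2\rho)}$. Since $\rho<\frac{n}{2d}$, we have $\tau_0<1$ and $\tau_0\leq4\rho$. Choose $\tau_0<\tau<\tau'<\min\{1,2\tau_0\}$. For each large $k$, choose an admissible $t$ with
\begin{equation}
\label{eqn:choice}
p^k\asymp t^{\tau dn/2}.
\end{equation}
Let $I=\Z+p^k\Z[\theta]$, and let $x_k=\sigma(I)\in X_d$.

The index of $I$ in $\Z[\theta]$ is $p^{kn}$. By Lemma \ref{poly}, Lemma \ref{padic}(\ref{all}) and (\ref{eqn:regulator}),
$$\disc(x_kA)\asymp p^{2kn}t^{dn}\asymp p^{2k(n+1/\tau)}\qquad\text{and}\qquad\vol(x_kA)\gg p^{kn}.$$
The inequality $\tau>\tau_0$ is equivalent to $\frac{n}{2(n+1/\tau)}>\rho$. Hence $\vol(x_kA)\geq\disc(x_kA)^{\rho}$ for large $k$.

Let $\Lambda_t$ be the lattice spanned by the vectors $\Log\omega_i/\log t$. By (\ref{eqn:simplex}), we have $\Lambda_t=\Psi_t\Lambda_*$ for linear maps $\Psi_t$ which tend to the identity. Since $\omega_d^d\in cU_t$, every $\boldsymbol{\lambda}\in\Lambda_t$ has the form $\Log\alpha/\log t$, where $\alpha\in\omega_d^jU_t$ and $0\leq j<d$. Such an $\alpha$ lies in $\Z[\theta]$ and has bounded norm. In particular, $p^k\alpha\in I$.

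The covolume of $\sigma(I)$ is $\asymp p^{kn}t^{dn/2}$. Rescale the lattice $x_k\exp(\mathbf{y}\log t)\epsilon$ to have covolume $1$. By (\ref{eqn:choice}), it then contains a non-zero vector of length
$$\ll\frac{p^k\,t^{f_{\Lambda_t}(\mathbf{y})}}{p^{kn/d}\,t^{n/2}}\asymp t^{f_{\Lambda_t}(\mathbf{y})-(1-\tau)\frac n2}.$$
The functions $f_{\Lambda_t}\circ\Psi_t$ converge uniformly to $f_{\Lambda_*}$. Since $\tau'>\tau$, this length tends to $0$ uniformly for $\mathbf{y}\notin\Psi_tE_{\tau'}$. By Mahler's compactness criterion, $\mu(X_d)$ is at most the density of $E_{\tau'}$. As $\tau'<\min\{1,8\rho\}$, the theorem follows from Lemma \ref{covering}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{scar}}
\label{sec:Compact}
In this section, $B$ is a division algebra of degree $d\geq3$, and $p$ is a good prime. Then $B$ splits at $p$, and we identify $\cO\otimes\Z_p$ with $M_d(\Z_p)$. Define
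$$\bG=\SL_d(\R)\times\SL_d(\Z_p)\qquad\text{and}\qquad\widetilde{X}=\cO^1\backslash\bG,$$
where $\cO^1$ is embedded diagonally. The space $\widetilde{X}$ is compact. Using the operator norms attached to the supremum norms on $\R^d$ and $\Q_p^d$, put
$$\bG_{\delta}=\{(\xi,\xi')\in\bG:\Vert\xi-1\Vert<\delta,\ \Vert\xi'-1\Vert_p<\delta\}.$$
For $\alpha\in K_t$, we now write $\sigma(\alpha)$ and $\varsigma(\alpha)$ for the diagonal matrices with entries $\sigma_j(\alpha)$ and $\varsigma_j(\alpha)$.

By strong approximation \cite[Theorem 7.12]{PR}, we have $\SL_d(\Q_p)=\cO[1/p]^1\SL_d(\Z_p)$. So we may define $\pi:\SL_d(\R)\times\SL_d(\Q_p)\rightarrow X_B$ by
\begin{equation}
\label{eqn:pi}
\pi(g,\kappa)=\Gamma\eta^{-1}g,\qquad\text{where }\eta\in\cO[1/p]^1\text{ and }\kappa\in\eta\SL_d(\Z_p).
\end{equation}
This map is left invariant under $\cO[1/p]^1$, right invariant under $\SL_d(\Z_p)$, and right equivariant under $\SL_d(\R)$.

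The following proposition places the fields $K_t$ near finitely many given points, with an accuracy which is a fixed negative power of $t$. Its proof is postponed to \S\ref{sec:Position}.

\begin{proposition}
\label{position}
Let $(g_1,\kappa_1),\dots,(g_s,\kappa_s)\in\bG$. There is $C\geq1$ such that for every small $\delta>0$, there are an integer $M\in[\delta^{-1},\delta^{-C}]$, positive diagonal matrices $h_1,\dots,h_s\in\SL_d(\R)$, and a set $\mathcal{T}\subseteq[M^3,2M^3]$ of $\gg M^2$ admissible integers with the following property. For every $t\in\mathcal{T}$, the Galois group of $P_t$ is $S_d$, and there are an embedding $K_t\subseteq B$ and an element $(g,\kappa)\in\bG$ such that
\begin{enumerate}
\item\label{integral} $M\theta\in\cO$ and $U_t\subseteq\cO^1$,
\item\label{frame} $g^{-1}\alpha g=\sigma(\alpha)$ and $\kappa^{-1}\alpha\kappa=\varsigma(\alpha)$ for every $\alpha\in K_t$, and
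\item\label{near} $(gh_i,\kappa)\in\cO^1(g_i,\kappa_i)\bG_{\delta}$ for $i=1,\dots,s$.
\end{enumerate}
\end{proposition}

For $k\geq0$, let $w_k=1+p^{-k}E_{12}\in\SL_d(\Q_p)$, where $E_{12}$ is the matrix unit. Our orbits will be those of the points $\pi(g,\kappa w_k)$.

\begin{lemma}
\label{size}
Let $t$ and $(g,\kappa)$ be as in Proposition \ref{position}, and let $x=\pi(g,\kappa w_k)$. Then $xA$ is compact, its field is isomorphic to $K_t$, and
$$\vol(xA)\gg p^k,\qquad\disc(xA)\ll(p^{2k}M^4)^{dn}.$$
\end{lemma}

\begin{proof}
Write $x=\Gamma\eta^{-1}g$ as in (\ref{eqn:pi}). By (\ref{frame}), the orbit is compact with field $\eta^{-1}K_t\eta$. Its order is isomorphic to $I=K_t\cap\eta\cO\eta^{-1}$. Since $\eta\in\kappa w_k\SL_d(\Z_p)$, both $p^k\eta$ and $p^k\eta^{-1}$ lie in $\cO$. By (\ref{integral}), $I$ contains $p^{2k}M\theta$. Together with Lemma \ref{poly} and $t\leq2M^3$, this gives the bound on the discriminant.

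If $u\in U_t\cap I$, then the matrix
$$w_k^{-1}\varsigma(u)w_k=\varsigma(u)+p^{-k}\big(\varsigma_1(u)-\varsigma_2(u)\big)E_{12}$$
has entries in $\Z_p$. So $\varsigma_1(u)\equiv\varsigma_2(u)\pmod{p^k}$. The bound on the volume now follows from Lemma \ref{padic}(\ref{one}) and (\ref{eqn:regulator}).
\end{proof}

The orbit $xA$ consists of $\gg p^k$ pieces, each the image of a fundamental domain for $U_t$. The next lemma gives a condition under which every piece spends a fixed proportion of its time near a given set. Let $V_{\delta}$ be the image in $G$ of $\{\xi\in\SL_d(\R):\Vert\xi-1\Vert\leq\delta^{1/2}\}$.

\begin{lemma}
\label{shadow}
Let $x$ be as in Lemma \ref{size}, and assume that $\delta\leq p^{-2k}$. Let $Y\subseteq X_B$ be a closed $A$-invariant set, and suppose that for some $i$,
\begin{equation}
\label{eqn:stay}
\pi(g_i,\kappa_iaw_k)\in Y\qquad\text{for every diagonal }a\in\SL_d(\Z_p).
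\end{equation}
Then $\mu_{xA}(YV_{\delta})\gg1$, with a constant independent of $\delta$, $t$ and $k$.
\end{lemma}

\begin{proof}
Let $u\in U_t$ and $a=\varsigma(u)^{-1}$. By (\ref{integral}) and (\ref{frame}),
$$x\sigma(u)=\pi(ug,\kappa w_k)=\pi(g,u^{-1}\kappa w_k)=\pi(g,\kappa aw_k).$$
By (\ref{near}), there is $(\xi,\xi')\in\bG_{\delta}$ with $(gh_i,\kappa)\in\cO^1(g_i\xi,\kappa_i\xi')$. Since $\Vert\xi'-1\Vert_p<p^{-2k}$, the matrix $(aw_k)^{-1}\xi'aw_k$ lies in $\SL_d(\Z_p)$. Therefore
$$x\sigma(u)h_i=\pi(g_i\xi,\kappa_i\xi'aw_k)=\pi(g_i,\kappa_iaw_k)\,\xi\in Y\xi.$$

Put $R=\frac14\log\frac1\delta$, and let $h=\exp(\mathbf{y})\epsilon$ with $\Vert\mathbf{y}\Vert_{\infty}\leq R$. Then $\Vert h^{-1}\xi h-1\Vert\leq e^{2R}\delta=\delta^{1/2}$, and so
$$x\sigma(u)h_ih\in Y\,h^{-1}\xi h\subseteq YV_{\delta}.$$
Hence $\mu_{xA}(YV_{\delta})$ is at least the density of the union of the balls of radius $R$ around the points of $\log h_i+\Log U_t$. By Lemma \ref{units} and $t\geq\delta^{-3}$, these balls are disjoint, and the density is $\gg(R/\log t)^n$. This is $\gg1$, because $t\leq2\delta^{-3C}$.
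\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $Y_i=\Gamma g_iL$ with $g_i\in\SL_d(\R)$, and let $F_i\subseteq B$ be the corresponding field. Choose the good prime $p$ so that it splits completely in every $F_i$, and so that $\cO_{F_i}\otimes\Z_p\subseteq\cO\otimes\Z_p$. The $m$ minimal idempotents of $F_i\otimes\Q_p$ then decompose $\Z_p^d$ into $m$ summands of rank $r$. Hence there is $\kappa_i\in\SL_d(\Z_p)$ such that $\kappa_i^{-1}(F_i\otimes\Q_p)\kappa_i$ is the algebra of matrices which are scalar on each block.

We claim that (\ref{eqn:stay}) holds with $Y=Y_i$ for every $k$. Let $B_i$ be the centralizer of $F_i$ in $B$. It is a central simple algebra of degree $r\geq2$ over $F_i$, and it splits at all the infinite places. Since $r\geq2$, the matrix $aw_ka^{-1}$ is a unipotent element of the first block. Thus
$$\lambda=\kappa_i\,aw_ka^{-1}\,\kappa_i^{-1}$$
is an element of $B_i\otimes\Q_p$ whose reduced norm over $F_i\otimes\Q_p$ is $1$. By strong approximation for the norm one group of $B_i$, there is $\eta\in B_i\cap\cO[1/p]^1$ with $\lambda\in\eta\SL_d(\Z_p)$. Then $\kappa_iaw_k=\lambda\kappa_ia\in\eta\SL_d(\Z_p)$, and so
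$$\pi(g_i,\kappa_iaw_k)=\Gamma\eta^{-1}g_i=\Gamma g_i\,(g_i^{-1}\eta^{-1}g_i)\in\Gamma g_iL=Y_i.$$
This proves the claim.

For large $k$, apply Proposition \ref{position} with $\delta=p^{-2k}$. Choose any $t\in\mathcal{T}$, and let $x_k=\pi(g,\kappa w_k)$. The field of $x_kA$ has Galois group $S_d$. By Lemma \ref{size} and $M\leq p^{2Ck}$,
$$\vol(x_kA)\gg p^k\qquad\text{and}\qquad\disc(x_kA)\ll p^{(2+8C)dnk}.$$
So $\vol(x_kA)\geq\disc(x_kA)^{\rho}$ for large $k$, if $\rho<\frac{1}{(2+8C)dn}$.

By Lemma \ref{shadow}, there is $c_0>0$ such that $\mu_{x_kA}(Y_iV_{p^{-2k}})\geq c_0$ for every $i$ and all large $k$. Since $X_B$ is compact, every limit $\mu$ gives mass at least $c_0$ to every closed neighbourhood of $Y_i$. As $Y_i$ is closed, $\mu(Y_i)\geq c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scar}]
Write $x_0A=\Gamma g_1A$ with $g_1\in\SL_d(\R)$, and take $s=1$ and $\kappa_1=1$. Since $w_0\in\SL_d(\Z_p)$, condition (\ref{eqn:stay}) holds with $k=0$ and $Y=x_0A$. For small $\delta$, Proposition \ref{position} and Lemmas \ref{size} and \ref{shadow} attach to every $t\in\mathcal{T}$ a compact orbit with field $K_t$. This orbit has discriminant $\ll M^{4dn}$ and volume $\gg1$, and its measure gives mass $\gg1$ to $x_0AV_{\delta}$.

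We check that many of these orbits are distinct. The unit $u_1$ determines $\theta/t$, and hence it determines $t$, since $Q(\theta/t)=ct^{-d}$. Also, $\Vert\Log u_1\Vert_{\infty}\ll\log M$. In a totally real field of degree $d$, the non-zero vectors of the unit lattice have length bounded below in terms of $d$, so there are $O((\log M)^n)$ units of this size. Thus each field arises from $O((\log M)^n)$ values $t\in\mathcal{T}$, and we obtain $\gg M^2(\log M)^{-n}$ distinct orbits.

Their discriminants lie in $O(\log M)$ dyadic intervals. So for small $\delta$, there is a collection $\mathcal{Y}$ of at least $M$ of these orbits with discriminants in one interval $[\Delta,2\Delta]$. It satisfies
$$\vol(\mathcal{Y})\gg M\gg\Delta^{1/(4dn)}\qquad\text{and}\qquad\mu_{\mathcal{Y}}(x_0AV_{\delta})\gg1.$$
Only finitely many compact orbits have discriminant below a given bound \cite[\S2]{ELMV}, so $\Delta\rightarrow\infty$ as $\delta\rightarrow0$. We conclude as in the proof of Theorem \ref{main}.
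\end{proof}

\subsection{Proof of Proposition \ref{position}}
\label{sec:Position}
Fix a prime $\ell\nmid cp$, and identify $\cO\otimes\Z_{\ell}$ with $M_d(\Z_{\ell})$. We shall use the uniform decay of matrix coefficients in higher rank.

\begin{theorem}[{\cite[Theorem 1.1]{O}, \cite[\S3]{KS}}]
\label{decay}
Let $d\geq3$. There are $\beta>0$ and an integer $l_0$ with the following properties.
\begin{enumerate}
\item In every unitary representation of $\SL_d(\R)$ without non-zero invariant vectors, all smooth vectors $\varphi,\psi$ satisfy $|\langle h\varphi,\psi\rangle|\ll\Vert h\Vert^{-\beta}S(\varphi)S(\psi)$ for $h\in\SL_d(\R)$. Here $S$ is the Sobolev norm of order $l_0$.
\item In every unitary representation of $\SL_d(\Q_{\ell})$ without non-zero invariant vectors, all $\SL_d(\Z_{\ell})$-fixed vectors $\varphi,\psi$ satisfy $|\langle h\varphi,\psi\rangle|\ll\Vert h\Vert_{\ell}^{-\beta}\Vert\varphi\Vert\Vert\psi\Vert$ for $h\in\SL_d(\Q_{\ell})$.
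\end{enumerate}
\end{theorem}

\begin{lemma}
\label{hit}
There is $C_0\geq1$ such that the following hold for every small $\delta>0$ and all $z,z'\in\bG$.
\begin{enumerate}
\item\label{real} If $h\in\SL_d(\R)$ and $\Vert h\Vert\geq\delta^{-C_0}$, then $z\bG_{\delta}(h,1)$ meets $\cO^1z'\bG_{\delta}$.
\item\label{hecke} If $\ell^{\nu}\geq\delta^{-C_0}$, then there is $\gamma\in\cO[1/\ell]^1$ with $\ell^{\nu}\gamma^{\pm1}\in\cO$ and $\gamma z\in z'\bG_{\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the compact space
$$\widehat{X}=\cO[1/\ell]^1\backslash\big(\bG\times\SL_d(\Q_{\ell})\big)$$
with its invariant probability measure. By strong approximation, $\widehat{X}/\SL_d(\Z_{\ell})=\widetilde{X}$, and each of the groups $\SL_d(\R)$ and $\SL_d(\Q_{\ell})$ acts ergodically on $\widehat{X}$. So Theorem \ref{decay} applies to the functions of mean zero in $L^2(\widehat{X})$.

Since $\widetilde{X}$ is compact, there is $C_1$ with the following property. For all small $\delta$ and all $z$, there is a function $\varphi_z\geq0$ on $\widetilde{X}$, smooth in the real variable and supported in the image of $z\bG_{\delta/4}$, whose integral is $1$ and which satisfies $\Vert\varphi_z\Vert\leq S(\varphi_z)\leq\delta^{-C_1}$. By Theorem \ref{decay}, for $h$ in either of the two groups,
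$$\langle h\varphi_{z'},\varphi_z\rangle=1+O\big(\Vert h\Vert^{-\beta}\delta^{-2C_1}\big).$$
Take $C_0\geq1$ with $C_0>2C_1/\beta$. Then this is positive whenever $\Vert h\Vert\geq\delta^{-C_0}$ and $\delta$ is small, which proves (\ref{real}).

For (\ref{hecke}), take $h=\diag(\ell^{\nu},\ell^{-\nu},1,\dots,1)\in\SL_d(\Q_{\ell})$. Positivity gives $\gamma\in\cO[1/\ell]^1$, $\xi_1,\xi_2\in\bG_{\delta/4}$ and $k_1,k_2\in\SL_d(\Z_{\ell})$ such that $\gamma(z\xi_1,k_1h)=(z'\xi_2,k_2)$. The first coordinate gives $\gamma z=z'\xi_2\xi_1^{-1}\in z'\bG_{\delta}$. The second gives $\gamma=k_2h^{-1}k_1^{-1}$ in $\SL_d(\Q_{\ell})$, so that $\ell^{\nu}\gamma^{\pm1}\in\cO$.
\end{proof}

We next find a small ball all of whose points visit every target.

\begin{lemma}
\label{visits}
Let $z_1,\dots,z_s\in\bG$. There is $C_2\geq1$ such that for every small $\delta>0$, there are $z\in\bG$ and positive diagonal matrices $h_1,\dots,h_s\in\SL_d(\R)$ with
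$$z\bG_{\delta^{C_2}}(h_i,1)\subseteq\cO^1z_i\bG_{\delta}\qquad\text{for }i=1,\dots,s.$$
\end{lemma}

\begin{proof}
For $s=1$, take $z=z_1$, $h_1=1$ and $C_2=1$. Suppose that $z$ and $\delta'=\delta^{C_2}$ work for the first $s-1$ targets. Put $N=(\delta'/4)^{-C_0}$ and $h_s=\diag(N,N^{-1},1,\dots,1)$. By Lemma \ref{hit}(\ref{real}), there is $z'\in z\bG_{\delta'/4}$ with $z'(h_s,1)\in\cO^1z_s\bG_{\delta'/4}$.

Let $\delta''=\delta'/(4N^2)$. Then $z'\bG_{\delta''}\subseteq z\bG_{\delta'}$, so the first $s-1$ conditions hold for this smaller ball. Moreover,
$$z'\bG_{\delta''}(h_s,1)\subseteq z'(h_s,1)\bG_{\delta'/4}\subseteq\cO^1z_s\bG_{\delta}.$$
Since $\delta''$ is at least a fixed power of $\delta$, this completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{position}]
Apply Lemma \ref{visits} to the points $z_i=(g_i,\kappa_i)$, and let $z$, $h_i$ and $C_2$ be as there. Let $\nu$ be the least integer with $\ell^{\nu}\geq\delta^{-C_0C_2}$, and put
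$$M=cp\,\ell^{2\nu}.$$
Then $\delta^{-1}\leq M\leq\delta^{-C}$ for a constant $C$. Let $\mathcal{T}$ be the set of multiples $t\in[M^3,2M^3]$ of $M$ such that $p^2\nmid t$ and $P_t$ has Galois group $S_d$. There are $\gg M^2$ multiples satisfying the first condition, and by Lemma \ref{poly}, only $O(M^{3/2}\log M)$ of them fail the second. Hence $|\mathcal{T}|\gg M^2$.

Let $t\in\mathcal{T}$, and use Lemma \ref{poly} to embed $K_t$ in $B$ with $\theta\in\cO$. The eigenvalues of $\theta$ are real and distinct, and its $p$-adic eigenvalues lie in $\Z_p$ and are distinct modulo $p$. So there is $(g',\kappa')\in\bG$ with $g'^{-1}\theta g'=\sigma(\theta)$ and $\kappa'^{-1}\theta\kappa'=\varsigma(\theta)$. By Lemma \ref{hit}(\ref{hecke}), there is $\gamma\in\cO[1/\ell]^1$ with $\ell^{\nu}\gamma^{\pm1}\in\cO$ such that
$$(g,\kappa):=(\gamma g',\gamma\kappa')\in z\bG_{\delta^{C_2}}.$$

Replace the embedding of $K_t$ by its conjugate under $\gamma$. Then (\ref{frame}) holds, and (\ref{near}) follows from the choice of $z$. In the new embedding, $\ell^{2\nu}\Z[\theta]\subseteq\cO$, and in particular $M\theta\in\cO$. Finally, $\ell^{2\nu}$ divides $t/c$, so Lemma \ref{units} gives
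$$U_t\subseteq1+\ell^{2\nu}\Z[\theta]\subseteq\cO.$$
The elements of $U_t$ have norm $1$, which proves (\ref{integral}). This completes the proof of Proposition \ref{position}, and with it the proofs of Theorems \ref{main} and \ref{scar}.
\end{proof}

\begin{thebibliography}{ELMV11}
\bibitem[ABC56]{ABC} N. C. Ankeny, R. Brauer and S. Chowla, \emph{A note on the class-numbers of algebraic number fields}, Amer. J. Math. \textbf{78} (1956), 51--61.
\bibitem[Cas52]{C} J. W. S. Cassels, \emph{The product of $n$ inhomogeneous linear forms in $n$ variables}, J. London Math. Soc. \textbf{27} (1952), 485--492.
\bibitem[DGL25]{DGL} N.-T. Dang, N. Gargava and J. Li, \emph{Density of shapes of periodic tori in the cubic case}, arXiv:2502.12754.
\bibitem[ELMV09]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. \textbf{148} (2009), 119--174. Numbering follows arXiv:math/0607815.
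\bibitem[ELMV11]{ELMV3} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011), 815--885.
\bibitem[KS94]{KS} A. Katok and R. J. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994), 131--156.
\bibitem[Oh02]{O} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.
\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem[Rei75]{R} I. Reiner, \emph{Maximal orders}, Academic Press, 1975.
\bibitem[Ser92]{Se} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.
\bibitem[Sha17]{S} U. Shapira, \emph{Full escape of mass for the diagonal group}, Int. Math. Res. Not. (2017), no. 15, 4704--4731.
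\bibitem[SA24]{SA} N. Soffer Aranov, \emph{Counterexamples to Minkowski's conjecture and escape of mass in positive characteristic}, Combinatorics and Number Theory \textbf{13} (2024), no. 3, 179--205.
\bibitem[SY23]{SY} O. N. Solan and Y. Yifrach, \emph{Tori approximation of families of diagonally invariant measures}, Geom. Funct. Anal. \textbf{33} (2023), 1354--1378.
\end{thebibliography}
\end{document}
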